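\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\Gap}[1]{\textup{(G$_{#1}$)}}
\newcommand{\Vol}[1]{\textup{(V$_{#1}$)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
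\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The optimal gap for log Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a log Calabi--Yau threefold pair has standard coefficients apart from one coefficient $t<1$, then $t\leq\frac{1805}{1806}$. The same number is the largest lc threshold less than $1$ on lc fourfolds with standard boundary. As corollaries, klt Calabi--Yau threefold pairs and exceptional Fano type threefold pairs with standard coefficients are $\frac1{1806}$-lc. All these bounds are optimal. In every dimension, we prove that Koll\'ar's conjecture on minimal volumes implies the conjectured optimal gap.
\end{abstract}

\maketitle

\section{Introduction}

All varieties are defined over $\mathbb C$. We let $\Gamma:=\{1-\frac1m\mid m\in\Zz_{>0}\}\cup\{1\}$ be the standard set. We let $s_1,s_2,\ldots=2,3,7,43,\dots$ be the Sylvester sequence and put $q_j:=s_1\cdots s_j=s_{j+1}-1$. Thus $q_1,q_2,q_3,q_4=2,6,42,1806$, and $\sum_{i\leq j}\frac1{s_i}=1-\frac1{q_j}$.

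By the theorems of Hacon, M\textsuperscript{c}Kernan and Xu \cite{HMX14}, neither the coefficients of log Calabi--Yau pairs nor lc thresholds can approach $1$ from below, once the dimension is fixed and the rest of the boundary is standard. The size of this gap is a basic constant of explicit birational geometry. For instance, Liu \cite{Liu22} showed that it bounds the singularities of exceptional pairs in any dimension, and deduced from this the first explicit bound for complements on surfaces. The gap is expected to be $\frac1{q_{d+1}}$, both for log Calabi--Yau pairs of dimension $d$ and for lc thresholds in dimension $d+1$ (\cite[8.16]{Kol97}, \cite[Remark 2.6]{Liu22}; see also \cite{ETW22}). This is elementary for $d=1$, and Koll\'ar \cite{Kol94} obtained the value $\frac1{42}$ for $d=2$. We settle the case $d=3$.

\begin{thm}\label{thm: global}
Let $(X,B+tC)$ be a projective lc pair of dimension $3$ such that $K_X+B+tC\equiv0$, $B\in\Gamma$, $C\neq0$ is an effective Weil divisor, and $t<1$. Then $t\leq\frac{1805}{1806}$.
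\end{thm}

\begin{thm}\label{thm: local}
Let $(X,B)$ be an lc pair of dimension $\leq4$ with $B\in\Gamma$, and $D$ an effective $\Qq$-Cartier Weil divisor. If $\lct(X,B;D)<1$, then $\lct(X,B;D)\leq\frac{1805}{1806}$.
\end{thm}

These bounds are attained by the pair
\begin{equation}\label{eq: example}
\Bigl(\Pp^3,\ \tfrac12H_1+\tfrac23H_2+\tfrac67H_3+\tfrac{42}{43}H_4+\tfrac{1805}{1806}H_5\Bigr),
\end{equation}
where the $H_i$ are general planes, and by the hypersurface $x^2+y^3+z^7+w^{43}=0$ in $\mathbb C^4$.

Our main tool works in all dimensions. It links the gap to another conjecture of Koll\'ar \cite{Kol94}, which says that $\vol(K_X+B)\geq q_{g+2}^{-g}$ for any projective lc pair $(X,B)$ of dimension $g$ with $B\in\Gamma$ and $K_X+B$ big.

\begin{thm}\label{thm: volume implies gap}
Let $d$ be a positive integer. Assume that Koll\'ar's volume conjecture holds in all dimensions $g<d$. Then Theorem \ref{thm: global} holds in dimension $d$, and Theorem \ref{thm: local} holds in dimension $\leq d+1$, with the optimal constant $1-\frac1{q_{d+1}}$ in place of $\frac{1805}{1806}$.
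\end{thm}

For $d=3$ we need the volume conjecture for surfaces. We know of no reference for it, so we give a proof in Section \ref{sec: surface}. Theorems \ref{thm: global} and \ref{thm: local} are therefore unconditional, and so are the following corollaries. The first one is the threefold version of \cite[Corollary 1.3]{Liu22}.

\begin{cor}\label{cor: mld}
Let $(X,B)$ be a projective threefold pair with $B\in\Gamma$. Assume either that $(X,B)$ is klt and $K_X+B\equiv0$, or that $(X,B)$ is an exceptional Fano type pair. Then $(X,B)$ is $\frac1{1806}$-lc. This is optimal in both cases.
\end{cor}

\begin{cor}\label{cor: volume}
Let $(X,B)$ be a projective lc threefold pair such that $B\in\Gamma$, $\lfloor B\rfloor\neq0$, and $K_X+B$ is ample. Then $(K_X+B)^3\geq\frac1{1806^3}$, and this is optimal.
\end{cor}

As in Koll\'ar's work on surfaces, we reduce to Picard number one and apply adjunction to $C$. The difficulty is then to bound $C^d$ from above without any loss (Theorem \ref{thm: rank one}). We do this with the Harder--Narasimhan slopes of the tangent sheaf of a cone over $X$. Jets bound $C^d$ in terms of the product of the slopes, and the gaps in lower dimensions bound their partial sums.

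Several ideas come from earlier work. Our jet estimate is a version for cones of an estimate of Bie and Yu \cite[Section 3]{BY26}, which builds on \cite{LZ26}. They also combine it with foliations and majorization, in order to bound the degree of Gorenstein Fano fourfolds of Picard number one. They control the slopes through integrality of intersection numbers, which is not available here; Lemma \ref{lem: leaves} takes its place. The majorization step goes back to the study of Egyptian fractions \cite{Sou05}. Lemma \ref{lem: nonvanishing} adapts to pairs of general type the argument by which Loginov \cite[Lemmas 2.4 and 3.1]{Log26} bounds complements on surfaces. For gaps on surfaces with other coefficient sets, see \cite{LS23,HS26}. We do not prove the gap conjecture for $d\geq4$; see Remark \ref{rem: next}.

\section{Preliminaries}

Our terminology is that of \cite{KM98,BCHM10}. We write $B\in\Phi$ if all coefficients of $B$ belong to the set $\Phi$. An open subset is \emph{big} if its complement has codimension $\geq2$.

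\begin{defn}
For $0<\epsilon\leq\frac12$, put $\Phi(\epsilon):=\Gamma\cup(1-\epsilon,1]$. A component of a boundary is \emph{$\epsilon$-critical} if its coefficient lies in $(1-\epsilon,1)$. For $d\geq1$ we consider two statements.
\begin{itemize}
\item[\Gap{d}] If $(X,\Delta)$ is a projective lc pair of dimension $d$ with $K_X+\Delta\equiv0$ and $\Delta\in\Phi(1/q_{d+1})$, then $\Delta$ has no $1/q_{d+1}$-critical component.
\item[\Vol{d}] If $(X,B)$ is a projective lc pair of dimension $d$ with $K_X+B$ big and $B\in\Gamma$, then $\vol(K_X+B)\geq q_{d+2}^{-d}$.
\end{itemize}
We write \Gap{<d} for the conjunction of the statements \Gap{g} with $1\leq g<d$.
\end{defn}

\begin{rem}\label{rem: curves}
\Gap{1} holds. Indeed, if one coefficient on $\Pp^1$ lies in $(\frac56,1)$, then the sum of the others lies in $(1,\frac76)$, and no sum of elements of $\Phi(\frac16)$ does.

\Vol{1} is the Hurwitz bound. More precisely, let $(T,B)$ be a curve pair with $B\in\Gamma$ and $\deg(K_T+B)>0$. The degree is $\frac1{42}$ for the orbifold $\Pp^1$ of type $(2,3,7)$, it is $\frac1{24}$ for type $(2,3,8)$, and it is $\geq\frac1{20}$ otherwise. It is $\geq\frac16$ if $\lfloor B\rfloor\neq0$.
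\end{rem}

\begin{lem}\label{lem: adjunction}
Let $(X,\Delta)$ be an lc pair and $S$ the normalization of a component of $\lfloor\Delta\rfloor$. Let $(S,\Delta_S)$ be the lc pair given by adjunction. If $\Delta\in\Gamma$, then $\Delta_S\in\Gamma$. If $\Delta\in\Phi(\epsilon)$, then $\Delta_S\in\Phi(\epsilon)$, and any prime divisor on $S$ which maps into an $\epsilon$-critical component of $\Delta$ is $\epsilon$-critical.
\end{lem}

\begin{proof}
We use the formula for the different \cite[Section 3.3]{Kol13} at a prime divisor $P\subset S$. There are two possibilities. In the first, the coefficient of $P$ is $1$ and no other component of $\Delta$ passes through the image of $P$. In the second, the coefficient is $1-\frac1m(1-\sum k_ib_i)$, where $m,k_i\in\Zz_{>0}$ and the $b_i$ are the coefficients of the other components through that image. We have $b_i\geq\frac12$ and $\sum k_ib_i\leq1$. So $\sum k_ib_i$ is $0$, $1$, or a single $b_i$, and the last case occurs whenever some $b_i>\frac12$.
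\end{proof}

\begin{lem}\label{lem: local}
Assume \Gap{<d}. Let $\epsilon\leq1/q_d$, and let $(X,\Delta)$ be an lc pair of dimension $\leq d$ with $\Delta\in\Phi(\epsilon)$.
\begin{enumerate}
\item If $C\geq0$ is an $\Rr$-Cartier divisor supported on $\epsilon$-critical components of $\Delta$, then $\Supp C$ contains no lc center of $(X,\Delta)$.
\item If $X$ is $\Qq$-factorial, then the pair stays lc when the coefficients of any $\epsilon$-critical components are raised to $1$.
\item Suppose that $X$ is projective and $\Qq$-factorial, $\rho(X)=1$, $K_X+\Delta\equiv0$, and $\lfloor\Delta\rfloor\neq0$. Then $\Delta$ has no $\epsilon$-critical component.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that $\Supp C$ contains an lc center. Let $\pi\colon(Y,\Delta_Y)\to(X,\Delta)$ be a $\Qq$-factorial dlt modification. Write $\pi^*C=C_Y+G$, where $C_Y$ is the strict transform. For $0<\eta\ll1$, the pair $(Y,\Delta_Y+\eta C_Y)$ is lc and $(X,\Delta+\eta C)$ is not. Hence $G\neq0$.

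By the negativity lemma \cite[Lemma 3.6.2]{BCHM10}, some component $E$ of $G$ is covered by $\pi$-contracted curves $\Sigma$ with $C_Y\cdot\Sigma=-G\cdot\Sigma>0$. So $C_Y\cap E$ dominates $\pi(E)$. Apply Lemma \ref{lem: adjunction} to $E$, and restrict to a component of a general fiber of $E\to\pi(E)$. We get a projective lc pair of dimension $<d$ with numerically trivial log canonical divisor, coefficients in $\Phi(\epsilon)$, and an $\epsilon$-critical component. This contradicts \Gap{<d}.

(2) Raise the coefficients linearly. If the lc threshold were reached before they became $1$, then (1) would fail for the pair at the threshold.

(3) If $\dim X\geq2$, any two prime divisors on $X$ meet in codimension two. So the claim follows from Lemma \ref{lem: adjunction} and \Gap{<d}. If $X$ is a curve, the coefficients other than a chosen $1$ are $\geq\frac12$ and add up to $1$. So none of them lies in $(\frac12,1)$.
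\end{proof}

\begin{lem}\label{lem: threshold}
Assume \Gap{<g}. Let $(W,\Theta+C)$ be a projective log smooth lc pair of dimension $g\geq1$ such that $\Theta\in\Gamma$, $C$ is reduced (possibly zero), and $K_W+\Theta+C$ is big. Let $c$ be the least $t\geq0$ for which $K_W+\Theta+tC$ is pseudo-effective.
\begin{enumerate}
\item If \Gap{g} also holds, then $c\leq1-1/q_{g+1}$.
\item If $c>1-1/q_g$, then a general point of $W$ lies on a complete curve disjoint from $\lfloor\Theta\rfloor$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $c<1$. Put $\epsilon:=1/q_{g+1}$ in case (1) and $\epsilon:=1/q_g$ in case (2), and suppose that $c>1-\epsilon$. Choose $t\in(1-\epsilon,c)$. By \cite{BCHM10}, a $(K_W+\Theta+tC)$-MMP with scaling ends with a Mori fiber space $W'\to V$. Let $\Theta'$ and $C'$ be the strict transforms.

Since $K_{W'}+\Theta'+cC'$ is pseudo-effective, $C'$ is ample over $V$, and $K_{W'}+\Theta'+t'C'\equiv_V0$ for some $t'\in(t,c]$. The pair $(W',\Theta'+t'C')$ is lc by Lemma \ref{lem: local}(2). Its restriction to a general fiber has an $\epsilon$-critical component. In case (1) this is a contradiction.

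In case (2), \Gap{<g} forces $V$ to be a point, and then $\lfloor\Theta'\rfloor=0$ by Lemma \ref{lem: local}(3). Hence a big open subset of $W'$ embeds into $W\setminus\lfloor\Theta\rfloor$. General complete intersection curves on $W'$ lie in this subset.
\end{proof}

We need two results of Campana and P\u aun. For a foliation $\cG$ and a divisor $\Delta$, we let $\Delta^h$ be the part of $\Delta$ whose components are not $\cG$-invariant.

\begin{thm}[{\cite[Theorems 1.1 and 3.4]{CP19}, cf. \cite[Proposition 4.1]{Dru17}}]\label{thm: CP}
Let $X$ be a $\Qq$-factorial normal projective variety and $\cG\subset T_X$ a nonzero foliation.
\begin{enumerate}
\item If all nonzero torsion-free quotients of $\cG$ have positive degree with respect to a fixed ample divisor, then $\cG$ is algebraically integrable.
\item Let $\Delta$ be a $\Qq$-boundary. Let $W\to X$ be a log resolution of $(X,\Delta)$ on which $\cG$ is induced by a morphism with connected general fiber $G$. Let $\Delta_W$ be the strict transform of $\Delta$ plus the reduced exceptional divisor. If $K_G+\Delta_W|_G$ is big, then $K_{\cG}+\Delta^h$ is pseudo-effective.
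\end{enumerate}
\end{thm}

The cited theorems concern smooth varieties. For (1), apply the first of them on a resolution. For (2), note that the hypothesis persists on higher models. So we may assume that the fibration has an snc discriminant, and that all divisors exceptional over its base are exceptional over $X$. We then push the conclusion forward to $X$.

\section{The Picard number one case}

\begin{thm}\label{thm: rank one}
Let $d\geq2$ and assume \Gap{<d}. Let $(X,B+C)$ be a $\Qq$-factorial projective lc pair of dimension $d$ such that $\rho(X)=1$, $B\in\Gamma$, $\lfloor B\rfloor=0$, and $C$ is a prime divisor. Suppose that $K_X+B+(1-\delta)C\equiv0$, where $0<\delta<1/q_d$. Then
\[
C^d\leq\frac{q_d^2\,\delta}{1-q_d\,\delta}.
\]
\end{thm}

Equality holds for \eqref{eq: example} with $C=H_5$, and for its analogues in all dimensions.

\subsection{Slopes of the cone}

We keep the assumptions of Theorem \ref{thm: rank one}. Put $L:=K_X+B+C\equiv\delta C$. For a prime divisor $P$ on $X$, write its coefficient in $B$ as $1-\frac1{m_P}$.

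Let $X^\circ\subset X$ be a big open subset on which $X$ and $\Supp B$ are smooth. We shrink it as needed, keeping it big. Let $\cX\to X^\circ$ be the root stack with order $m_P$ along each $P$. Then $L$ defines a line bundle $\cL=\omega_{\cX}(C)$ on $\cX$, on which the stabilizers act faithfully. So the associated $\mathbb G_m$-torsor $Y$ is a smooth variety of dimension $d+1$, and $\cX=[Y/\mathbb G_m]$. The space of functions of weight $k$ on $Y$ is $R_k:=H^0(X,\lfloor kL\rfloor)$.

We identify sheaves on $\cX$ with equivariant sheaves on $Y$. The tangent bundle of $Y$ then becomes the middle term of the Atiyah sequence of $\cL$,
\[
0\longrightarrow\Oo_{\cX}\longrightarrow\cE\longrightarrow T_{\cX}\longrightarrow0.
\]
The first Chern class of a sheaf on $\cX$ is a $\Qq$-divisor class on $X$, and we define the degree by $c_1\equiv\deg\cdot\,C$. Thus $\deg\cL=\delta$ and $\deg\cE=1-\delta$.

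The usual theory of slopes applies on $\cX$. To see this, take a finite Galois cover $X'\to X$, with $X'$ normal, whose ramification index over each $P$ is divisible by $m_P$. Over a big open subset it factors through a flat map to $\cX$. The Harder--Narasimhan filtration of a pulled-back sheaf is Galois invariant, so it comes from $\cX$. In particular, tensor operations preserve semistability on $\cX$, because they do so on $X'$ \cite[Section 3.1]{HL10}.

Let $w_1\geq\dots\geq w_{d+1}$ be the Harder--Narasimhan slopes of $\cE$, listed with multiplicity. Then $\sum w_i=1-\delta$.

\begin{lem}\label{lem: jets}
If $w_{d+1}>0$, then $C^d\cdot w_1\cdots w_{d+1}\leq\delta$.
\end{lem}

\begin{proof}
Let $V:=\bigoplus_{k\leq m}R_k$, viewed as a space of functions on $Y$, and put $h:=\dim V$. The equivariant bundle $\cK_0:=V\otimes\Oo_Y$ corresponds to $\bigoplus_{k\leq m}R_k\otimes\cL^{-k}$. For $l\geq1$, let $\cK_l\subset\cK_0$ be the kernel of the map that takes jets of order $l-1$. Then $\cK_l=0$ for $l\gg0$, and $\cK_l/\cK_{l+1}$ embeds into $\Sym^l\cE^\vee$.

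The slopes of $\Sym^l\cE^\vee$ are the numbers $-\langle w,\alpha\rangle$ with $\alpha\in\Zz_{\geq0}^{d+1}$ and $|\alpha|=l$. A subsheaf of rank $r$ has degree at most the sum of the $r$ largest slopes. Summing over $l$, we find a set $A\subset\Zz_{\geq0}^{d+1}$ with $h$ elements such that
\begin{equation}\label{eq: jets}
\delta\sum_{k\leq m}k\dim R_k=-\deg\cK_0\geq\sum_{\alpha\in A}\langle w,\alpha\rangle.
\end{equation}

Let $m\to\infty$. Since $\dim R_k\sim L^dk^d/d!$, we have $h\sim L^dm^{d+1}/(d+1)!$, and the left side of \eqref{eq: jets} is asymptotic to $\frac{d+1}{d+2}\delta mh$. The right side is smallest when $A$ fills a simplex $\{\langle w,\alpha\rangle\leq\lambda\}$. In that case $\lambda^{d+1}\sim(d+1)!\,h\prod w_i$, and the sum is asymptotic to $\frac{d+1}{d+2}\lambda h$. Hence $\delta^{d+1}\geq L^d\prod w_i=\delta^dC^d\prod w_i$.
\end{proof}

\begin{lem}\label{lem: leaves}
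If $1\leq j\leq d$ and $w_j>\max\{w_{j+1},0\}$, then $w_1+\dots+w_j\leq1-1/q_j$.
\end{lem}

\begin{proof}
Let $\cF\subset\cE$ be the Harder--Narasimhan term of rank $j$. We must show that $\deg\cF\leq1-1/q_j$.

\medskip\noindent\textbf{Step 1}. We construct a foliation on $X$.

The Lie bracket on $Y$ gives an equivariant $\Oo_Y$-linear map $\wedge^2\cF\to\cE/\cF$. It vanishes since $2w_j>w_{j+1}$. So the image of $\cF$ in $T_X$ is generically closed under the bracket, and its saturation is a foliation $\cG$ on $X$. It is nonzero because $\deg\cF>0=\deg\Oo_{\cX}$. The sheaf $\cF$ maps generically onto any torsion-free quotient of $\cG$, so every nonzero such quotient has positive degree. By Theorem \ref{thm: CP}(1), $\cG$ is algebraically integrable.

Let $\cG_{\cX}\subset T_{\cX}$ be the corresponding saturated subsheaf. We have $c_1(\cG_{\cX})=-(K_{\cG}+B^h)$. Indeed, near a general point of a component $(x=0)$ of $B$, put $x=z^m$. If the component is invariant, local generators of $\cG$ lift to generators of $\cG_{\cX}$. If it is not, the generator $\partial_x$ is replaced by $\partial_z=mz^{m-1}\partial_x$.

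There are two cases.
\begin{enumerate}
\item[(a)] $\cF$ contains $\Oo_{\cX}$. Then $\cF/\Oo_{\cX}=\cG_{\cX}$ has rank $j-1$, and we put $Z:=0$.
\item[(b)] $\cF\to\cG_{\cX}$ is injective, and both sheaves have rank $j$. We let $Z\geq0$ be the zero divisor of its determinant, viewed as a $\Qq$-divisor on $X$. The coefficient of $Z$ along $P$ lies in $\frac1{m_P}\Zz$.
\end{enumerate}
In both cases,
\begin{equation}\label{eq: foliation}
K_{\cG}+B^h+Z+(\deg\cF)\,C\equiv0.
\end{equation}
Shrink $X^\circ$ so that $\cF$ and $\cG_{\cX}$ are subbundles of $\cE$ and $T_{\cX}$.

\medskip\noindent\textbf{Step 2}. We bound a pseudo-effective threshold on the leaves.

Let $\Theta$ be obtained from $B$ by raising the coefficients along $\Supp Z$ to $1$. Then $\Theta^h\leq B^h+Z$. Put $C_0:=0$ if $C\subset\Supp Z$, and $C_0:=C$ otherwise. Take a log resolution $\pi\colon W\to X$ of $(X,\Theta+C_0)$ such that $\pi^{-1}(X\setminus X^\circ)$ is a divisor and $\cG$ is induced by a morphism from $W$ with connected general fiber $G$. Let $\Theta_W$ be the strict transform of $\Theta$ plus the reduced exceptional divisor, and let $C_W$ be the strict transform of $C_0$. Write $\Theta_G$ and $C_G$ for their restrictions to $G$.

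Since $(X,B+C)$ is lc, we have $K_W+\Theta_W+C_W\geq\pi^*L$. So $K_G+\Theta_G+C_G$ is big. We claim that $K_G+\Theta_G+(1-1/q_j)C_G$ is pseudo-effective. In case (a) we have $\dim G=j-1<d$, and this is Lemma \ref{lem: threshold}(1).

In case (b) we have $\dim G=j\leq d$. Suppose that the claim fails. By Lemma \ref{lem: threshold}(2), a general point of $G$ lies on a complete curve disjoint from $\lfloor\Theta_G\rfloor$. Its image in $X$ is a complete curve in $X^\circ\setminus\Supp Z$ which is tangent to $\cG$ and not contained in $\Supp B$. A finite cover of this curve gives a map $\nu\colon\Sigma\to\cX$ from a smooth projective curve. The differential of $\nu$ takes values in $\nu^*\cG_{\cX}$, and $\nu^*\cF\to\nu^*\cG_{\cX}$ is an isomorphism. So the differential lifts to a map $T_\Sigma\to\nu^*\cE$. Such a lift splits the Atiyah sequence of $\nu^*\cL$, that is, it is a holomorphic connection on $\nu^*\cL$. Thus $\nu^*\cL$ has degree zero on $\Sigma$. This is impossible, as $L$ is ample.

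\medskip\noindent\textbf{Step 3}. For any rational $c\in(1-1/q_j,1)$, the divisor $K_G+\Theta_G+cC_G$ is big by Step 2. By Theorem \ref{thm: CP}(2), $K_{\cG}+\Theta^h+cC_0^h$ is pseudo-effective. Hence so is the larger divisor $K_{\cG}+B^h+Z+cC$. Now \eqref{eq: foliation} gives $\deg\cF\leq c$, and we let $c$ tend to $1-1/q_j$.
\end{proof}

\subsection{Proof of Theorems \ref{thm: rank one} and \ref{thm: volume implies gap}}

\begin{proof}[Proof of Theorem \ref{thm: rank one}]
Let $j\geq1$ be the number of positive slopes. Their sum is at least $1-\delta>1-1/q_d$. So $j=d+1$ by Lemma \ref{lem: leaves}.

Put $u_i:=1/s_i$ for $i\leq d$ and $u_{d+1}:=1/q_d-\delta>0$, and let $S_j:=\sum_{i\leq j}(w_i-u_i)$. Then $S_{d+1}=0$. By Lemma \ref{lem: leaves}, $S_j\leq0$ whenever $j\leq d$ and $w_j>w_{j+1}$. Using $\log x\geq1-1/x$ and summation by parts, we get
\[
\sum_{i=1}^{d+1}\log\frac{w_i}{u_i}\geq\sum_{i=1}^{d+1}\frac{w_i-u_i}{w_i}=\sum_{j=1}^dS_j\Bigl(\frac1{w_j}-\frac1{w_{j+1}}\Bigr)\geq0.
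\]
Thus $\prod w_i\geq\prod u_i=(1-q_d\delta)/q_d^2$. The theorem now follows from Lemma \ref{lem: jets}.
\end{proof}

\begin{prop}\label{prop: induction}
If $d\geq2$, then \Gap{<d} and \Vol{d-1} imply \Gap{d}.
\end{prop}

\begin{proof}
Put $\epsilon:=1/q_{d+1}$. Let $(X,\Delta)$ be a counterexample to \Gap{d}, with an $\epsilon$-critical component $C$. After a dlt modification, we may assume that it is $\Qq$-factorial and dlt. Run a $(K_X+\Delta-\eta C)$-MMP with scaling, where $0<\eta\ll1$. Each step is $(K_X+\Delta)$-trivial and $C$-positive. So the MMP ends with a Mori fiber space on which $C$ is relatively ample, and the base is a point by \Gap{<d}. We may therefore assume that $(X,\Delta)$ is $\Qq$-factorial and lc, with $\rho(X)=1$. By Lemma \ref{lem: local}(3), $\lfloor\Delta\rfloor=0$.

Suppose that there are two $\epsilon$-critical components $C_1$ and $C_2$. Label them so that $C_1\equiv\lambda C_2$ with $\lambda\leq1$, and let $c_1$ be the coefficient of $C_1$. Put $\Delta':=\Delta+(1-c_1)(C_1-\lambda C_2)$. Then $K_X+\Delta'\equiv0$, and $(X,\Delta')$ is lc by Lemma \ref{lem: local}(2). In $\Delta'$, the coefficient of $C_1$ is $1$, and that of $C_2$ lies in $(1-2\epsilon,1)$. Since $2\epsilon\leq1/q_d$, this contradicts Lemma \ref{lem: local}(3).

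Hence $\Delta=B+(1-\delta)C$ with $B\in\Gamma$, $\lfloor B\rfloor=0$, and $0<\delta<\epsilon$. The pair $(X,B+C)$ is lc by Lemma \ref{lem: local}(2). Adjunction gives an lc pair $(S,B_S)$ on the normalization $S$ of $C$, with $B_S\in\Gamma$ and $K_S+B_S\equiv\delta C|_S$ ample. By Theorem \ref{thm: rank one} and the identity $q_{d+1}=q_d(q_d+1)$,
\[
\vol(K_S+B_S)=\delta^{d-1}C^d\leq\frac{q_d^2\,\delta^d}{1-q_d\,\delta}<\frac{q_d^2\,\epsilon^d}{1-q_d\,\epsilon}=q_{d+1}^{-(d-1)}.
\]
This contradicts \Vol{d-1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: volume implies gap}]
By Remark \ref{rem: curves} and Proposition \ref{prop: induction}, \Gap{g} holds for all $g\leq d$. Put $\epsilon:=1/q_{d+1}$. Suppose that $(X,B+tC)$ is lc, with $B\in\Gamma$, $C$ an effective Weil divisor, and $t\in(1-\epsilon,1)$. Then $C$ is reduced and has no common component with $B$. So $B+tC\in\Phi(\epsilon)$, and all components of $C$ are $\epsilon$-critical. The global statement now follows from \Gap{d}. The local statement follows from Lemma \ref{lem: local}(1) in dimension $d+1$, because at the lc threshold some lc center is contained in the given divisor.

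The constant is attained by $(\Pp^d,\sum_{i=1}^{d+1}(1-\frac1{s_i})H_i+(1-\epsilon)H_{d+2})$ with general hyperplanes $H_i$, and by the hypersurface $\sum_{i=1}^{d+1}x_i^{s_i}=0$.
\end{proof}

\section{The surface case}\label{sec: surface}

By Remark \ref{rem: curves} and Proposition \ref{prop: induction}, we know \Gap{1} and \Gap{2}. In this section we prove \Vol{2}. We regard sections of $\lfloor n(K_S+B)\rfloor$ on a surface $S$ as rational $n$-canonical forms $\sigma$ with $\ddiv\sigma+nB\geq0$.

\begin{lem}\label{lem: nonvanishing}
Let $(S,B)$ be a projective log smooth klt surface pair with $B\in\Gamma$ and $K_S+B$ big. Let $n$ be the least positive integer such that $\lfloor n(K_S+B)\rfloor$ has a nonzero section $\sigma$. Then:
\begin{enumerate}
\item $\ord_E\sigma>-n$ for every prime divisor $E$ over $S$, and $\sigma$ is not a proper power of a rational pluricanonical form.
\item Euler's function satisfies $\varphi(n)\leq21$. In particular, $n\leq66$ and $n\neq65$.
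\end{enumerate}
\end{lem}

\begin{proof}
(1) The first claim holds because $(S,B)$ is klt, and the second because $n$ is minimal.

(2) We may assume that $n\geq2$. By (1), adjoining a $2$-form $\omega$ with $\omega^n=\sigma$ gives a cyclic extension of $\mathbb C(S)$ of degree $n$. The $n$-th power of any $\mu_n$-eigenform $\omega'$ descends to $S$, so $\ord_E\omega'\in\frac1n\Zz$ is defined for every $E$ over $S$. By the ramification formula, $\omega'$ is regular on a smooth model if and only if all these orders are $>-1$. In particular, $\omega$ is regular. So the extension has a unique smooth minimal model $Y$, and $\mu_n$ acts on $Y$.

Let $\omega'$ be a nonzero regular eigenform. Choose $1\leq j\leq n$ so that $\tau:=\omega'\omega^{j-1}$ is invariant. Then $\tau$ is a rational $j$-canonical form on $S$. Along a curve $P\subset S$ with coefficient $1-\frac1m$ in $B$, we have
\[
\ord_P\tau>-1-(j-1)\Bigl(1-\frac1m\Bigr).
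\]
So the integer $m(\ord_P\tau+j)$ is at least $j$, which means that $\ord_P\tau\geq-j(1-\frac1m)$. Hence $\tau$ is a section of $\lfloor j(K_S+B)\rfloor$, and $j=n$. Thus $\mu_n$ acts on $H^0(Y,K_Y)$ through a single faithful character.

Put $p:=h^0(Y,K_Y)\geq1$. The action on $H^2(Y,\mathbb C)$ is defined over $\Qq$, so each of the $\varphi(n)$ faithful characters occurs there with multiplicity $\geq p$. There is also an invariant ample class. Since $K_Y^2\geq0$, Noether's formula gives
\[
p\,\varphi(n)+1\leq b_2(Y)=10+12p-8h^1(Y,\Oo_Y)-K_Y^2\leq10+12p.
\]
Therefore $\varphi(n)\leq21$.
\end{proof}

\begin{prop}\label{prop: surface}
\Vol{2} holds.
\end{prop}

\begin{proof}
Let $(S,B)$ be a counterexample. Pass to a log resolution, giving coefficient $1$ to the exceptional curves, and then replace each coefficient $1$ by $1-\frac1m$ with $m\gg0$. So we may assume that $(S,B)$ is log smooth and klt, and that $L:=K_S+B$ is big with $\vol(L)<1806^{-2}$. Take $n$ and $\sigma$ as in Lemma \ref{lem: nonvanishing}, and put $D:=\ddiv\sigma+nB\geq0$.

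Let $\pi\colon W\to S$ be a log resolution of $(S,B+D)$. Let $\Theta_W$ have coefficient $1$ along the components of $D$ and the exceptional curves, and agree with $B$ elsewhere. If $B$ has coefficient $1-\frac1m$ along a component of $D$, then $D$ has coefficient $\geq\frac1m$ there. So $\pi_*\Theta_W\leq B+D$. We also have $K_W+\Theta_W\geq\pi^*L$. Hence $K_W+\Theta_W$ is big, of volume at most $(n+1)^2\vol(L)$.

Let $(S',\Theta')$ be the lc model of $(W,\Theta_W)$, and put $M:=K_{S'}+\Theta'$. Let $E_i$ be the components of $\lfloor\Theta'\rfloor$. By construction and Lemma \ref{lem: nonvanishing}(1), on $S'$ we have
\[
\ddiv\sigma+n\Theta'=\sum k_iE_i\quad\text{with }k_i\in\Zz_{>0}.
\]
This divisor is ample. It follows that
\begin{equation}\label{eq: surface}
\sum k_i\,(M\cdot E_i)=nM^2<\frac{n(n+1)^2}{1806^2}.
\end{equation}
By adjunction, each $M\cdot E_i$ is one of the degrees in Remark \ref{rem: curves}, so it is $\geq\frac1{42}$. The right side of \eqref{eq: surface} equals $\frac1{42}$ for $n=42$. Thus $43\leq n\leq66$, and the right side is less than $\frac1{11}$.

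In particular, the different on $E_i$ has no coefficient $1$. So $(S',\Theta')$ is plt near each $E_i$, and the $E_i$ are disjoint. As their union supports an ample divisor, there is only one of them. Call it $E$, and let $k$ be its multiplicity. Then $k\leq3$ and $nM\sim_{\Qq}kE$. Put $B':=\Theta'-E$. The pair $(S',B'+(1-\frac kn)E)$ has $\Qq$-trivial log canonical divisor, and it is klt by Lemma \ref{lem: nonvanishing}(1). Since $n>42$, \Gap{2} gives $k\geq2$. Hence $M\cdot E<\frac1{22}$, which leaves two cases.

\medskip\noindent\textbf{Case 1}. The curve $E$ has type $(2,3,7)$.

By the classification of plt surface germs \cite[Section 3.3]{Kol13}, near $E$ the pair $(S',B')$ is a smooth orbifold. In it, $E$ is a smooth orbifold curve with local groups of orders $2$, $3$, $7$, and both $M$ and $E$ define line bundles. So $E^2\in\frac1{42}\Zz$, and $\ell:=n/k=42E^2$ is an integer.

Adjoining a $k$-th root of $\sigma$, as an $\ell$-canonical form, gives a normal cyclic cover $S''\to S'$ of degree $k$. It is irreducible by Lemma \ref{lem: nonvanishing}(1). Near $E$, the form $\sigma$ is a nowhere vanishing section of the $k$-th power of the orbifold line bundle $\Oo(\ell M-E)$. So the cover is \'etale there in the orbifold sense. The $(2,3,7)$ triangle group has trivial abelianization, so the preimage of $E$ in $S''$ has $k\geq2$ connected components. But this preimage supports an ample divisor, a contradiction.

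\medskip\noindent\textbf{Case 2}. The curve $E$ has type $(2,3,8)$.

Then $k=2$, and \eqref{eq: surface} gives $n(n+1)^2>1806^2/12$, so $n\geq65$. By Lemma \ref{lem: nonvanishing}(2), $n=66$. Thus $K_{S'}+B'+\frac{32}{33}E\equiv0$ and $E^2=\frac{33}{24}=\frac{11}8$.

Run a $(K_{S'}+B')$-MMP. By \Gap{1} it cannot end with a fibration over a curve. So it ends with a surface $X$ of Picard number one, on which the image $C$ of $E$ satisfies $C^2\geq E^2$. By Lemma \ref{lem: local}(2), Theorem \ref{thm: rank one} applies with $d=2$ and $\delta=\frac1{33}$. It gives $C^2\leq\frac43<\frac{11}8$, a contradiction.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorems \ref{thm: global} and \ref{thm: local}]
\Vol{1} and \Vol{2} hold by Remark \ref{rem: curves} and Proposition \ref{prop: surface}. Apply Theorem \ref{thm: volume implies gap} with $d=3$. Its proof also gives \Gap{3}.
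\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: mld}]
Suppose first that $(X,B)$ is klt with $K_X+B\equiv0$, and that some prime divisor $E$ over $X$ has log discrepancy $a<\frac1{1806}$. If $E$ is exceptional, extract it by \cite[Corollary 1.4.3]{BCHM10}. In either case we get a crepant model on which $E$ has coefficient $1-a$ and all other coefficients are standard. This contradicts Theorem \ref{thm: global}.

For exceptional pairs we use \cite[Theorem 1.2]{Liu22}. It says that an exceptional Fano type pair of dimension $d$ with coefficients in $\Gamma$ is $\epsilon(d,\Gamma)$-lc. Here $\epsilon(d,\Gamma)$ is the smaller of two gaps below $1$ in dimension $d$: that of the numbers $t$ in Theorem \ref{thm: global}, and that of the lc thresholds in Theorem \ref{thm: local}. These two theorems give $\epsilon(3,\Gamma)=\frac1{1806}$.

The pair \eqref{eq: example} belongs to both classes, so the bound is optimal.
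\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: volume}]
Put $M:=K_X+B$, and let $S$ be a component of $\lfloor B\rfloor$. Let $\pi\colon W\to X$ be a log resolution. Write the strict transform of $B$ plus the reduced exceptional divisor as $\Theta+S_W$, where $S_W$ is the strict transform of $S$. By \Gap{3} and Lemma \ref{lem: threshold}(1), $K_W+\Theta+\frac{1805}{1806}S_W$ is pseudo-effective. Intersecting with $(\pi^*M)^2$ gives $M^3\geq\frac1{1806}M^2\cdot S$. By adjunction and Proposition \ref{prop: surface}, $M^2\cdot S\geq1806^{-2}$. Equality holds for the pair obtained from \eqref{eq: example} by raising the coefficient of $H_5$ to $1$.
\end{proof}

\section{Further remarks}

\begin{rem}[The next dimension]\label{rem: next}
Since \Gap{3} holds, Theorem \ref{thm: rank one} is unconditional for $d=4$, and \Gap{4} would follow from \Vol{3}. Let $(X,B)$ be a log smooth klt threefold pair with $B\in\Gamma$ and $K_X+B$ big, and suppose that $\lfloor n(K_X+B)\rfloor$ has a nonzero section. The argument leading to \eqref{eq: surface}, with Proposition \ref{prop: surface} in place of the Hurwitz bound, gives
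\[
\vol(K_X+B)\geq\frac1{1806^2\,n(n+1)^3}.
\]
This proves the bound in \Vol{3} whenever $n\leq1806$. Larger values of $n$ remain open. In particular, we have no substitute in dimension three for the use of Noether's formula in Lemma \ref{lem: nonvanishing}.
\end{rem}

\begin{rem}[Varieties without boundary]
For surfaces, the gap grows from $\frac1{42}$ to $\frac1{13}$ when $B=0$ \cite{LS23}. For threefolds with $B=0$, our results give the lower bound $\frac1{1806}$ for the gap, and for the minimal log discrepancies of klt Calabi--Yau and exceptional Fano threefolds. We do not expect this to be optimal; see \cite{ETW22} for the conjectured value in the Calabi--Yau case.
\end{rem}

\begin{thebibliography}{BCHM10}

\bibitem[BY26]{BY26} P.~Bie and Z.~Yu, \emph{Sharp anticanonical volume bounds for Gorenstein Fano fourfolds of Picard number one}, arXiv:2610.09419.

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~D.~Hacon, and J.~M\textsuperscript{c}Kernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

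\bibitem[CP19]{CP19} F.~Campana and M.~P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019), 1--49.

\bibitem[Dru17]{Dru17} S.~Druel, \emph{On foliations with nef anti-canonical bundle}, Trans. Amer. Math. Soc. \textbf{369} (2017), 7765--7787.

\bibitem[ETW22]{ETW22} L.~Esser, B.~Totaro, and C.~Wang, \emph{Calabi--Yau varieties of large index}, arXiv:2209.04597.

\bibitem[HMX14]{HMX14} C.~D.~Hacon, J.~M\textsuperscript{c}Kernan, and C.~Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. \textbf{180} (2014), 523--571.

\bibitem[HS26]{HS26} Y.~He and V.~V.~Shokurov, \emph{On the gap of thresholds}, arXiv:2610.30020.

\bibitem[HL10]{HL10} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[Kol94]{Kol94} J.~Koll\'ar, \emph{Log surfaces of general type; some conjectures}, Contemp. Math. \textbf{162} (1994), 261--275.

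\bibitem[Kol97]{Kol97} J.~Koll\'ar, \emph{Singularities of pairs}, Proc. Sympos. Pure Math. \textbf{62}, Part 1 (1997), 221--287.

\bibitem[Kol13]{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Liu22]{Liu22} J.~Liu, \emph{Remark on complements on surfaces}, arXiv preprint, 2022.

\bibitem[LS23]{LS23} J.~Liu and V.~V.~Shokurov, \emph{Optimal bounds on surfaces}, arXiv:2305.19248.

\bibitem[Log26]{Log26} K.~Loginov, \emph{Complements on log surfaces and threefolds}, arXiv:2612.26941.

\bibitem[LZ26]{LZ26} K.~Lyu and K.~Zhang, \emph{Quantized volume comparison for Fano manifolds, II}, arXiv:2608.17397.

\bibitem[Sou05]{Sou05} K.~Soundararajan, \emph{Approximating $1$ from below using $n$ Egyptian fractions}, arXiv:math/0502247.

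\end{thebibliography}

\end{document}
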